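\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{Prop}[definition]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cont}{\mathcal{C}}
\newcommand{\pol}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}

\begin{document}
\title[Polynomially convex embeddings are generic]
{Polynomially convex embeddings of closed manifolds are generic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
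A short proof is given of the theorem of Gupta and Shafikov that a closed
orientable $(2k+1)$-manifold, $k\geq 2$, can be realized in $\C^{3k}$ as a
polynomially convex submanifold, totally real off finitely many closed curves,
on which holomorphic polynomials are dense in the continuous functions. In fact,
a generic smooth map gives such a realization, and orientability is not needed.
Polynomial convexity comes from a Baire category argument for Jensen measures,
in which CR-singularities play no role. With an additional transversality
argument, convexity and approximation are also obtained for all closed
$m$-manifolds in $\C^{m+1}$, the least possible ambient dimension.
\end{abstract}
\maketitle

\section{Introduction}
By the theorems of Whitney and Weierstrass, a closed manifold can be placed in a
real Euclidean space, where polynomials in the coordinates approximate all its
continuous functions. If one uses complex coordinates and holomorphic
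polynomials instead, approximation is possible only when the image is
polynomially convex. This leads to a question of Izzo and Stout \cite{IzSt18}:
{\em how small can $n$ be if every closed smooth $m$-manifold is to embed
smoothly in $\Cn$ with polynomially convex image?}

\subsection*{Main result}
We give a new proof of the following theorem, which Gupta and Shafikov
established for orientable manifolds in \cite[Theorem~1.1]{GuSh21}.

\begin{theorem}\label{t.main}
Let $k\geq 2$, and let $M$ be a closed smooth manifold of dimension $2k+1$. Then
$M$ has a smooth embedding into $\C^{3k}$ whose image $M'$ has these properties:
\begin{enumerate}
\item $M'$ is totally real outside a finite union of simple closed curves;
\item $M'$ is polynomially convex;
\item every continuous function on $M'$ is a uniform limit of holomorphic
polynomials.
\end{enumerate}
Moreover, such embeddings form a residual subset of $\cont^\infty(M,\C^{3k})$.
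\end{theorem}

Here the {\em hull} $\widehat X$ of a compact set $X\subset\Cn$ consists of the
points $q$ such that $|P(q)|\leq\max_X|P|$ for every holomorphic polynomial $P$,
and $X$ is {\em polynomially convex} if $\widehat X=X$. We write $\pol(X)$ for
the closure of the holomorphic polynomials in $\cont(X)$. A submanifold is
{\em totally real} at a point if its tangent space there contains no complex
line; its remaining points are its {\em CR-singularities}.

Earlier work on the smooth problem starts from the fact that a compact totally
real submanifold of $\Cn$ of dimension $m<n$ has polynomially convex
perturbations \cite{FoRo93,Fo94,LoWo09}. This settles the range
$n\geq\lfloor 3m/2\rfloor$, $m\geq 2$. Below that range CR-singularities appear,
and the standard tool is a relative form of the perturbation theorem, due to
Arosio and Wold \cite{ArWo19}. Its proof is an induction over grids of cubes that
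uses stability results for hulls of totally real manifolds and approximation by
automorphisms of $\Cn$.

To apply this tool, Gupta and Shafikov \cite{GuSh21} replace a tube around each
CR-singular curve by a polynomially convex model. This requires the
Beloshapka--Coffman normal form, homotopy groups of Stiefel manifolds and an
$h$-principle. They later reached $n=\lfloor 5m/4\rfloor$ in \cite{GuSh25}.
Independently, Arosio, Samuelsson Kalm and Wold \cite{ArSaWo25} obtained $n=m+1$
for $m\leq 11$, and then $n=\lfloor 5m/4\rfloor-1$ for $m\geq 12$, by combining
jet transversality with a strengthening of the theorem of \cite{ArWo19}. Their
method is the shortest previous route to Theorem~\ref{t.main} known to us. All of
these proofs depend on the relative perturbation theorem.

The proof below uses no perturbation theorem for hulls. Part~(2) needs only the
theorems of Baire, Weierstrass and Whitney, and the existence of Jensen measures.
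Parts~(1) and~(3) are then obtained as in \cite{GuSh21}, from Thom's
transversality theorem and a classical approximation theorem.

\subsection*{Idea of the proof}
Take $n+1$ disjoint coordinate balls in $M$. As $\dim M<n$, a small perturbation
of a map $f:M\to\Cn$ sends them into $n+1$ algebraic hypersurfaces with no common
point. If a Jensen measure gives positive mass to a hypersurface, then the point
that it represents lies on that hypersurface. Hence no Jensen measure charges all
of the balls. This device is not new: it appears in the proof of
\cite[Lemma~3.1]{ArWo19}, which follows L{\o}w and Wold \cite{LoWo09}. There it
is applied to cubes that nearly fill the manifold, and most of the work goes into
controlling the hull of what lies between the cubes.

Our observation is that the complement of the balls can be ignored. The maps that
have a Jensen measure with mass at least $\eps$ on each ball form a {\em closed}
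set, which is therefore nowhere dense. Baire's theorem now treats countably many
choices of balls and of $\eps$ at once. It follows that every Jensen measure of a
generic map is carried by at most $n$ points, and finite sets are polynomially
convex.

\subsection*{Limitations of the method}
A category argument produces no explicit embedding, and it does not tell us
whether polynomial convexity persists under small perturbations. We also do not
treat the second theorem of \cite{GuSh21}, on hulls without analytic disks.

\subsection*{Embeddings in the least possible dimension}
The argument just sketched uses only the inequality $\dim M<n$. Two more lemmas,
which are not needed for Theorem~\ref{t.main}, extend the approximation statement
to the same range.

\begin{theorem}\label{t.sharp}
Let $M$ be a closed smooth manifold of dimension $m\geq 1$, and let $n>m$. For a
residual set of $f\in\cont^\infty(M,\Cn)$, the map $f$ is an embedding, $f(M)$ is
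polynomially convex, and $\pol(f(M))=\cont(f(M))$.
\end{theorem}

No closed $m$-dimensional submanifold of $\C^m$ is polynomially convex
\cite[Corollary~2.3.5]{St07}. So the answer to the question of Izzo and Stout is
$n=m+1$, the value found for topological embeddings by Vodovoz and Zaidenberg
\cite{VoZa71}. The case $m\geq 12$ was left open in \cite{ArSaWo25}.

\subsection*{Structure of the paper}
Sections~\ref{sec_CR} and~\ref{sec_FT} record the classical facts that we use.
The category argument occupies Section~\ref{sec_generic}.
Theorem~\ref{t.main} is deduced in Subsection~\ref{subsec_main}, and
Theorem~\ref{t.sharp} in Subsection~\ref{subsec_sharp}.

\section{CR-geometric preliminaries}\label{sec_CR}

\subsection{Generic maps}
Throughout, $M$ is a closed smooth manifold of dimension $m$, and $n>m$. Let $\F$
be the Fr\'echet space $\cont^\infty(M,\Cn)$. A property holds for {\em generic}
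$f$ if it holds on a {\em residual} set, that is, a set containing a countable
intersection of dense open subsets of $\F$. Countable intersections of residual
sets are residual, and residual sets are dense by Baire's theorem. Since
$2n\geq 2m+1$, Whitney's theorem says that the embeddings form a dense open subset
of $\F$; see \cite[Chapter~2]{Hi76}.

We fix a countable family $\mathscr B$ of closed coordinate balls in $M$, each
contained in the domain of a chosen chart, whose interiors form a base for the
topology of $M$.

\subsection{CR-singularities}
Extend the differential of $f\in\F$ to complex tangent vectors by
$df(u+iv)=df(u)+i\,df(v)$. In a chart, this extension is the complex
$n\times m$ matrix $(\partial f_j/\partial x_l)$. If $f$ is an embedding and
$T=df(T_xM)$, the nonzero vectors in its kernel at $x$ correspond to the nonzero
vectors in $T\cap iT$. Thus $f(M)$ is totally real at $f(x)$ exactly when the
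matrix has rank $m$ at $x$. The following count is standard.

\begin{lemma}\label{lem_curves}
Let $m=2k+1$ and $n=3k$, where $k\geq 2$. For a generic embedding $f$, the
CR-singularities of $f(M)$ form a finite, possibly empty, union of disjoint smooth
simple closed curves.
\end{lemma}
\begin{proof}
The $1$-jets whose matrix has rank $m-r$ form a submanifold $W_r$ of
$J^1(M,\Cn)$ of real codimension $2r(n-m+r)=2r(k-1+r)$. By Thom's theorem
\cite[Chapter~3]{Hi76}, the $1$-jet of a generic $f$ is transverse to every
$W_r$. For $r\geq 2$ the codimension exceeds $m$, so the jet misses $W_r$. For
$r=1$ the codimension is $m-1$. Hence the closed set where the rank is less than
$m$ is a compact one-dimensional submanifold of $M$ without boundary.
\end{proof}

\section{Function-theoretic preliminaries}\label{sec_FT}

\subsection{Jensen measures}\label{subsec_Jensen}
In order to compare different maps, we keep all measures on $M$.

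\begin{definition}
Let $f\in\F$. A Borel probability measure $\mu$ on $M$ is a {\em Jensen measure
for $f$ with center $q\in\Cn$} if
\begin{equation}\label{eq_Jensen}
\log|P(q)|\leq\int_M\log|P\circ f|\,d\mu
\end{equation}
for every holomorphic polynomial $P$. Either side may equal $-\infty$.
\end{definition}

By \eqref{eq_Jensen}, the center lies in the hull of $f(\supp\mu)$. In the other
direction we have Bishop's theorem, a consequence of the Hahn--Banach theorem; see
\cite{Bi63} or \cite[Chapter~II]{Ga69}. {\em If $X\subset\Cn$ is compact and
$q\in\widehat X$, there is a Borel probability measure $\sigma$ on $X$ such that
$\log|P(q)|\leq\int\log|P|\,d\sigma$ for every holomorphic polynomial $P$.}
Thus, if $f$ is an embedding and $K\subset M$ is compact, each point of
$\widehat{f(K)}$ is the center of a Jensen measure for $f$ supported in $K$.

\subsection{Approximation on totally real sets}
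We use the theorem of O'Farrell, Preskenis and Walsh (\cite{OFPrWa84}; see also
\cite[\S 6.3]{St07}) in the form that it takes when combined with the Oka--Weil
theorem.

\begin{theorem}\label{thm_OPW}
Let $X\subset\Cn$ be compact and polynomially convex. Let $X_0\subset X$ be a
closed, possibly empty, set such that $X\setminus X_0$ lies in a totally real
smooth submanifold of $\Cn$. If $g\in\cont(X)$ and $g|_{X_0}\in\pol(X_0)$, then
$g\in\pol(X)$.
\end{theorem}

\section{Jensen measures of generic maps}\label{sec_generic}

\subsection{Moving balls into hypersurfaces}
In the next two lemmas, $B_0,\dots,B_n$ are pairwise disjoint members of
$\mathscr B$.

\begin{lemma}\label{lem_dense}
For a dense set of $f\in\F$, there are holomorphic polynomials $P_0,\dots,P_n$
with no common zero in $\Cn$ such that $P_j\circ f=0$ on $B_j$ for each $j$.
\end{lemma}
\begin{proof}
Let $h\in\F$. Choose smooth functions $\chi_0,\dots,\chi_n$ on $M$ with disjoint
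supports, such that $\chi_j=1$ on $B_j$ and $\supp\chi_j$ lies in the chart of
$B_j$. By the Weierstrass theorem, $h$ can be approximated on $\supp\chi_j$, with
any given number of derivatives, by a $\Cn$-valued polynomial $g_j$ in the $m$
coordinates of that chart. Since $n>m$, the $n$ components of $g_j$ are
algebraically dependent over $\C$. So $Q_j\circ g_j=0$ for some nonzero
holomorphic polynomial $Q_j$ on $\Cn$. Let $Z_j$ be the hypersurface $\{Q_j=0\}$.

The translates $Z_0+a_0,\dots,Z_n+a_n$ have a common point exactly when
$(a_0,\dots,a_n)$ is in the image of the map
\[
\Cn\times Z_0\times\dots\times Z_n\to(\Cn)^{n+1},\qquad
(q,z_0,\dots,z_n)\mapsto(q-z_0,\dots,q-z_n).
\]
The source is an algebraic variety of dimension $n+(n+1)(n-1)=n(n+1)-1$, so the
image has measure zero. We may therefore choose arbitrarily small $a_j\in\Cn$ for
which the polynomials $P_j(z)=Q_j(z-a_j)$ have no common zero. The map
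\[
f=h+\sum_{j=0}^n\chi_j\,(g_j+a_j-h)
\]
is as close to $h$ in $\F$ as we wish. It equals $g_j+a_j$ on $B_j$, so
$P_j\circ f=0$ there.
\end{proof}

\subsection{The category argument}
For $\eps>0$, let $\N(B_0,\dots,B_n;\eps)$ be the set of $f\in\F$ that have a
Jensen measure $\mu$, with any center, such that $\mu(B_j)\geq\eps$ for all $j$.

\begin{lemma}\label{lem_closed}
The set $\N=\N(B_0,\dots,B_n;\eps)$ is closed and nowhere dense in $\F$.
\end{lemma}
\begin{proof}
Let $f_\nu\in\N$ converge to $f$, and let $\mu_\nu$ be corresponding measures,
with centers $q_\nu$. Applying \eqref{eq_Jensen} to the coordinate functions shows
that $(q_\nu)$ is bounded. After passing to a subsequence, $q_\nu\to q$, and
$\mu_\nu$ converges weak-$*$ to a probability measure $\mu$. As $B_j$ is closed,
$\mu(B_j)\geq\limsup\mu_\nu(B_j)\geq\eps$. For a polynomial $P$ and $\delta>0$,
the continuous functions $\log(|P\circ f_\nu|+\delta)$ converge uniformly on $M$.
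Hence
\[
\log|P(q)|\leq\lim_{\nu\to\infty}\int_M\log(|P\circ f_\nu|+\delta)\,d\mu_\nu
=\int_M\log(|P\circ f|+\delta)\,d\mu .
\]
Letting $\delta\downarrow 0$ gives \eqref{eq_Jensen}, by monotone convergence. So
$f\in\N$, and $\N$ is closed.

It remains to see that $\N$ misses the dense set of Lemma~\ref{lem_dense}. Let $f$
and $P_0,\dots,P_n$ be as in that lemma, and let $\mu$ be a Jensen measure for $f$
with center $q$. If $\mu(B_j)>0$, then $\int\log|P_j\circ f|\,d\mu=-\infty$, and so
$P_j(q)=0$. This cannot hold for every $j$. Thus $f\notin\N$.
\end{proof}

\begin{Prop}\label{prop_generic}
A generic $f\in\F$ is an embedding such that every compact subset of $f(M)$ is
polynomially convex.
\end{Prop}
\begin{proof}
There are countably many sets $\N(B_0,\dots,B_n;1/\ell)$, where the
$B_j\in\mathscr B$ are pairwise disjoint and $\ell$ is a positive integer. By
Lemma~\ref{lem_closed}, a generic $f$ is an embedding that lies in none of them.
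Fix such an $f$.

Let $K\subset M$ be compact and $q\in\widehat{f(K)}$. Take a Jensen measure $\mu$
for $f$ with center $q$ and support in $K$. If $\supp\mu$ had $n+1$ distinct
points, they would be interior points of pairwise disjoint balls
$B_0,\dots,B_n\in\mathscr B$. Each of these balls would have positive mass, which
is excluded by the choice of $f$. So $f(\supp\mu)$ is finite, and hence
polynomially convex. Since $q$ lies in its hull,
$q\in f(\supp\mu)\subset f(K)$.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\subsection{Proof of Theorem~\ref{t.main}}\label{subsec_main}
As $k\geq 2$, we have $3k>2k+1$. A generic $f\in\cont^\infty(M,\C^{3k})$ therefore
satisfies the conclusions of both Lemma~\ref{lem_curves} and
Proposition~\ref{prop_generic}. These give (1) and (2) for $M'=f(M)$.

Let $\Gamma$ be the set of CR-singularities of $M'$. It is polynomially convex by
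Proposition~\ref{prop_generic}, and it is totally real because it is a
one-dimensional submanifold. Theorem~\ref{thm_OPW} with
$(X,X_0)=(\Gamma,\emptyset)$ gives $\pol(\Gamma)=\cont(\Gamma)$. The same theorem
with $(X,X_0)=(M',\Gamma)$ then gives $\pol(M')=\cont(M')$, which is (3). \qed

\subsection{Proof of Theorem~\ref{t.sharp}}\label{subsec_sharp}
For arbitrary $n>m$, the CR-singular set need not be a manifold, so we need a
substitute for Lemma~\ref{lem_curves}. Reducing approximation to totally real
pieces is a familiar strategy; see \cite{AnIzWe04,St06} for real-analytic sets,
and \cite{ArSaWo25,GuSh25} for the use of transversality to find such pieces. Here
it is enough to exclude curves that follow complex tangent directions to high
order.

\begin{lemma}\label{lem_jets}
For generic $f\in\F$, there is no pair $(\gamma,v)$, consisting of a smooth curve
$\gamma$ in $M$ with $\gamma'(0)\neq 0$ and a smooth real vector field $v$ along
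$\gamma$, such that
\begin{equation}\label{eq_tangent}
df_{\gamma(t)}\big(\gamma'(t)+iv(t)\big)=O(t^m)\quad\text{as }t\to 0.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to treat curves with $\gamma(0)$ in the interior of a fixed
$B\in\mathscr B$. In the chart of $B$, condition \eqref{eq_tangent} involves only
the Taylor polynomials of $\gamma$ and $v$ of orders $m$ and $m-1$, respectively.
These pairs of polynomials $\omega=(\gamma,v)$ range over an open set
$\Omega\subset\rl^{m(2m+1)}$. Let $\Phi(f,\omega)\in(\Cn)^m$ list the Taylor
coefficients of orders $0,\dots,m-1$ of the left side of \eqref{eq_tangent}. The
map $\Phi$ is continuous, linear in $f$, and smooth in $\omega$. As $\Omega$ is a
countable union of compact sets, the set of $f$ for which $\Phi(f,\cdot)$ has no
zero is a countable intersection of open sets. We must show that it is dense.

Let $H\subset\F$ be a finite-dimensional subspace whose restrictions to $B$ include
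all $\Cn$-valued polynomials of degree at most $m$. Given $\omega\in\Omega$, choose
a real affine function $y$ on $\rl^m$ with $y(\gamma(t))=t+O(t^2)$. If $h=c\,y^j$ on
$B$, where $c\in\Cn$ and $1\leq j\leq m$, then
\[
dh_{\gamma(t)}\big(\gamma'(t)+iv(t)\big)=j\lambda c\,t^{j-1}+O(t^j),\qquad
\lambda=1+i\,dy(v(0))\neq 0.
\]
So $\Phi(\cdot,\omega)$ maps $H$ onto $(\Cn)^m$. Consequently, for each $f\in\F$,
the equation $\Phi(f+h,\omega)=0$ defines a submanifold of $H\times\Omega$ of real
codimension $2nm>m(2m+1)=\dim\Omega$. Its projection to $H$ has measure zero. Hence
$\Phi(f+h,\cdot)$ has no zero for some arbitrarily small $h\in H$.
\end{proof}

\begin{lemma}\label{lem_piece}
Let $f$ be an embedding with the property in Lemma~\ref{lem_jets}, and let
$E\subset M$ be nonempty. Then some nonempty relatively open subset of $E$ lies in
a submanifold $S\subset M$ such that $f(S)$ is totally real.
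\end{lemma}
\begin{proof}
Consider the embedded submanifolds $S\subset M$, not necessarily closed, that
contain a nonempty relatively open subset $E'$ of $E$. The manifold $M$ is one of
them. Choose $S$ and $E'$ with $s=\dim S$ minimal. We may assume that $s\geq 1$.

Suppose that a smooth real function $u$ on an open set $U\subset S$ vanishes on
$E'\cap U$. Then $du$ also vanishes on $E'\cap U$: otherwise, near a point of
$E'\cap U$ where $du\neq 0$, the hypersurface $\{u=0\}$ would contradict
minimality. Applying this repeatedly to partial derivatives shows that $u$ vanishes
to infinite order at each point of $E'\cap U$.

Let $r$ be the largest complex rank of $d(f|_S)$ at points of $E'$, attained at
$p\in E'$. If $r=s$, a neighborhood of $p$ in $S$ is the required submanifold.
Suppose that $r<s$. Number local coordinates on $S$ so that
$\partial_1f,\dots,\partial_rf$ are linearly independent over $\C$ near $p$. Let
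$\sum_{j\leq r}c_j\partial_jf$ be the orthogonal projection of $\partial_{r+1}f$
onto their complex span. The functions $c_j$ are smooth, and we set
\[
L=\partial_{r+1}-\sum_{j\leq r}c_j\partial_j .
\]
By the maximality of $r$, $Lf=0$ on $E'$ near $p$. Hence $Lf$ vanishes to infinite
order at $p$. Since $\rea L\neq 0$, the integral curve $\gamma$ of $\rea L$ through
$p$ and the field $v=(\ima L)\circ\gamma$ form a pair satisfying
\eqref{eq_tangent}. This is a contradiction.
\end{proof}

A generic $f$ satisfies the conclusions of both Proposition~\ref{prop_generic} and
Lemma~\ref{lem_jets}. In particular, it is an embedding with polynomially convex
image. Suppose that $\pol(f(M))\neq\cont(f(M))$. Then some nonzero complex measure
$\sigma$ on $f(M)$ annihilates all holomorphic polynomials. Its support $X$ is
polynomially convex by Proposition~\ref{prop_generic}. By Lemma~\ref{lem_piece},
some nonempty relatively open set $V\subset X$ lies in a totally real submanifold.
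Theorem~\ref{thm_OPW} with $X_0=X\setminus V$ shows that $\pol(X)$ contains every
continuous function on $X$ that vanishes off $V$. Thus $\sigma$ vanishes on $V$,
which is impossible because $V$ is a nonempty relatively open subset of its
support. This proves Theorem~\ref{t.sharp}. \qed

\end{document}
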